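# Fermi surface and ground state energy of weakly interacting Fermi gases in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fermions in $d\ge2$ dimensions with a regular Fermi surface and an interaction of small strength $\lambda$, uniformly in the volume. Down to temperatures $\exp(-c\lambda^{-1/2})$ we prove that there is no phase transition, and that the two-point function is close to that of a free gas with a renormalized dispersion relation. Results of this type were known in two dimensions but not in three. We deduce that the momentum distribution of every ground state drops across an exponentially thin neighborhood of a Fermi surface. For the continuum gas with an ultraviolet cutoff, we show that the ground state energy density has an asymptotic expansion to all orders. The estimates are uniform in the range of the potential, so they apply to dense, weakly interacting gases. The proof uses a norm on Grassmann-valued fields in which propagators scale as in one dimension.

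## 1 Introduction

A basic problem in many-body theory is to control an extended Fermi gas beyond the first orders of perturbation theory. Most rigorous results on dense gases concern a box of fixed size and the Hamiltonian
$$\sum_i(-\Delta_i)+\rho^{-\alpha}\sum_{i<j}v(x_i-x_j),\tag{1}$$
where the density $\rho$ tends to infinity. Second order perturbation theory was justified in [HPR], and the random phase approximation in the mean-field scaling $\alpha=1-\frac2d$ in [BNPSS, CHN]. The momentum distribution of the corresponding trial state was computed in [BL]. Fournais, Ruba and Solovej [FRS] treated the strongly interacting case $\alpha<1-\frac2d$ and pointed out how little is known if the volume is sent to infinity first. In that limit, Graf and Solovej [GS] obtained the exchange energy of jellium. Recently Benedikter, Lill, Porta and Schlein [BLPS] proved the random phase upper bound in the mean-field scaling.

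In infinite volume even a weak interaction is a singular perturbation. The Fermi surface moves, and pairing is expected at exponentially small energies also for repulsive forces [KL]. Renormalized perturbation theory is finite order by order [BG, FT, FST], but this gives no bound on the true state. In two dimensions such bounds are known down to temperatures $e^{-c/\lambda}$ [DR, BGM], and at zero temperature for asymmetric Fermi curves [FKT]. These works cut the Fermi curve into sectors, and use that momentum conservation almost determines the sectors meeting at a vertex [FMRT]. This fails for $d\ge3$.

In three dimensions, Magnen and Rivasseau [MR] controlled a single energy scale. Disertori, Magnen and Rivasseau [DMR] bounded the completely convergent contributions to the multiscale expansion. To our knowledge the construction has not been completed, and for a general three-dimensional Fermi surface control was limited to temperatures above a fixed power of $\lambda$.

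We give a construction in every dimension, for temperatures above $\exp(-c\lambda^{-1/2})$ and without assumptions on the curvature of the Fermi surface. This is Theorem 1. It covers the three-dimensional Hubbard model away from the van Hove points. Corollary 2 and Theorem 3 draw conclusions about ground states.

Our smallness condition involves only the $L^1$ norm of the potential. In units of the Fermi momentum $k_F\sim\rho^{1/d}$, the potential in (1) becomes
$$\lambda\,k_F^{-d}v(\cdot/k_F),\qquad \lambda\sim\rho^{1-\frac2d-\alpha}.\tag{2}$$
With an ultraviolet cutoff, the results therefore hold in the thermodynamic limit for all $\alpha>1-\frac2d$, and for $\alpha=1-\frac2d$ if $v$ is small.

Let us describe the proof. At distance $E$ from the Fermi surface the propagator has norm $E^{-1}$ on $L^2$, but a much larger norm on $L^\infty$. Standard expansions need the latter, since they estimate fields pointwise. We use the fact that an *odd* element of a Grassmann algebra is bounded by its derivatives (Lemma 4), and measure the derivatives in a local $L^2$ norm. This gives a space of fields which is closed under triple products, and on which the propagator has norm $CE^{-1}$. The price is a factor $\log\beta$ per vertex. The rest is a multiscale expansion without sectors.

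Several ingredients have predecessors. Bounding an odd operator by its anticommutator is the idea behind Erdahl's representability condition [E] and the estimates of [C]. Grassmann variables are realized as operators in [OS], and in the stochastic approach of [ABDG, DFG]. Our local norm is modeled on the Agmon–Hörmander spaces [AH]. The scale-by-scale adjustment of the Fermi surface follows [BGM].

The results have three limitations. We do not treat strong interactions. The continuum model has an ultraviolet cutoff, as in [DR, DMR]. Finally, we do not verify Salmhofer's full Fermi liquid criterion [S], which asks for the range $\lambda\log\beta\le c$ and for second derivatives of the self-energy.

## 2 Statement of the main results

We consider fermions with two spin states on $(\mathbb Z/L\mathbb Z)^d$. The spinless case is the same. On Fock space let
$$H=\sum_{\mathbf k,s}e(\mathbf k)a^*_{\mathbf ks}a_{\mathbf ks}+V .$$
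The function $e$ includes the chemical potential. It is real and smooth on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and we assume
$$\nabla e(\mathbf k)\neq0\quad\text{whenever } e(\mathbf k)=0 .$$
The interaction is
$$V=\sum h(\mathbf x_1-\mathbf x_2)\,a^*_{\mathbf x_1s}a_{\mathbf x_2s}+\sum w(\mathbf x_1,\dots,\mathbf x_4)\,a^*_{\mathbf x_1s}a^*_{\mathbf x_2s'}a_{\mathbf x_4s'}a_{\mathbf x_3s},$$
where $h$ and $w$ are periodizations of translation invariant kernels on $\mathbb Z^d$. We put
$$\|V\|=\sum_{\mathbf x}(1+|\mathbf x|)|h(\mathbf x)|+\sum_{\mathbf x_2,\mathbf x_3,\mathbf x_4}\big(1+|\mathbf x_1-\mathbf x_3|+|\mathbf x_2-\mathbf x_4|\big)|w| .$$
For a pair potential this is, up to a constant, the $\ell^1$ norm.

We also allow perturbations $W$ which are arbitrary normally ordered polynomials with terms of degree 2 and 4. They may break any symmetry. If $W_2,W_4$ are the kernels, let
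$$\|W\|_*=\sum_{m=2,4}\ \sum_{\mathbf y_2,\dots,\mathbf y_m}\sup|W_m(\mathbf x,\mathbf x+\mathbf y_2,\dots,\mathbf x+\mathbf y_m)|,$$
with the supremum over $\mathbf x$ and the internal indices.

The two-point function in the Gibbs state at temperature $T=1/\beta$ is
$$\mathcal G(k)=\int_0^\beta e^{-ik_0\tau}\langle e^{\tau H}a_{\mathbf ks}e^{-\tau H}a^*_{\mathbf ks}\rangle\,d\tau,\qquad k=(k_0,\mathbf k),\quad k_0\in\pi T(2\mathbb Z+1).$$
For $V=0$ it equals $1/D(k)$, where $D(k)=ik_0+e(\mathbf k)$.

**Theorem 1.** *There are $c,C,\beta_0>0$, depending only on $d$ and $e$, with the following property. Let $L\ge\beta\ge\beta_0$, and let $V$ be self-adjoint with*
$$\|V\|\le\lambda,\qquad \varepsilon:=\lambda\log^2\beta\le c .$$

*(a) There is a smooth real function $\tilde e$ on $\mathbb T^d$ with $\|\tilde e-e\|_{C^1}\le C\varepsilon$ such that*
$$\big|(ik_0+\tilde e(\mathbf k))\,\mathcal G(k)-1\big|\le C\varepsilon\qquad\text{for all }k\text{ with }|k_0|\le1 .$$

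*(b) On the complex ball $\|W\|_*<\beta^{-C}$, the function $\operatorname{Tr}e^{-\beta(H+W)}/\operatorname{Tr}e^{-\beta H}$ has a holomorphic logarithm bounded by $\beta L^d$.*

By (b), the limiting free energy is analytic, and all pairing, magnetic and density susceptibilities are bounded uniformly in $L$. The function $\tilde e$ may depend on $\beta$ and $L$. Its zero set is the interacting Fermi surface.

Let $n(\mathbf k)$ be the occupation number per spin state. Fix a smooth $b\ge0$, supported in the unit ball, with $b(0)>0$. Let $\bar n(\mathbf k)$ be the average of $n(\mathbf p)$ with weight $b((\mathbf p-\mathbf k)/\eta)$, where $\eta=\beta^{-1/(d+4)}$.

**Corollary 2.** *Under the assumptions of Theorem 1, with constants that may also depend on $b$, the following holds.*

*(a) In the Gibbs state, $|n(\mathbf k)-(1+e^{\beta\tilde e(\mathbf k)})^{-1}|\le C\varepsilon$ for all $\mathbf k$.*

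*(b) In every ground state of $H$,*
$$|\bar n(\mathbf k)-\mathbf 1(\tilde e(\mathbf k)<0)|\le C(\varepsilon+\eta)\qquad\text{whenever }|\tilde e(\mathbf k)|\ge C\eta .$$

In (b), $\beta$ is a free parameter. For fixed small $\varepsilon$, the resolution is $\eta=\exp(-c\sqrt{\varepsilon/\lambda})$.

We turn to the continuum gas on $(\mathbb R/L\mathbb Z)^d$. Let $u$ be a smooth real radial function with compact support in $\{|\mathbf k|<\frac32\}$, and put $c_{\mathbf ys}=L^{-d/2}\sum_{\mathbf k}u(\mathbf k)e^{i\mathbf k\cdot\mathbf y}a_{\mathbf ks}$. For a real radial Schwartz function $v$, periodized, let
$$H_\lambda=\sum_{\mathbf k,s}(|\mathbf k|^2-1)a^*_{\mathbf ks}a_{\mathbf ks}+\frac\lambda2\sum_{s,s'}\iint v(\mathbf y-\mathbf y')\,c^*_{\mathbf ys}c^*_{\mathbf y's'}c_{\mathbf y's'}c_{\mathbf ys}\,d\mathbf y\,d\mathbf y' .$$

Modes with $|\mathbf k|\ge\frac32$ are free and have positive energy. For integer $L$, the remaining modes form a lattice model as above, with $e=|\mathbf k|^2-1$ for $|\mathbf k|\le2$ and $e\ge3$ elsewhere. Since $c_{\mathbf y}$ is a combination of lattice operators with rapidly decaying coefficients, $\|V\|\le C|\lambda|\|v\|_1$. Other values of $L$ are reduced to integers by a dilation which tends to the identity. Thus Theorem 1 and Corollary 2 apply.

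Let $\mathcal E(\lambda)=\lim_{L\to\infty}L^{-d}\inf\operatorname{spec}H_\lambda$.

**Theorem 3.** *There are real numbers $\mathcal E_0,\mathcal E_1,\dots$ such that for every $N$ and all $|\lambda|\le1$*
$$\Big|\mathcal E(\lambda)-\sum_{m=0}^N\mathcal E_m\lambda^m\Big|\le C_N|\lambda|^{N+1}.$$
*The constant $C_N$ depends only on $N,d,u$ and on bounds for $\|(\mathbf y\cdot\nabla)^mv\|_1$, $m\le N+2$.*

These norms do not change under $v\mapsto k_F^{-d}v(\cdot/k_F)$. By (2), for $\alpha>1-\frac2d$ the expansion therefore determines the energy density of the dense gas with cutoff up to any power of $\rho^{-1}$.

## 3 Proof

Multiplying $H$ by $\beta/\lceil\beta\rceil$, we may assume that $\beta$ is an integer. All constants are uniform under this change. Put $\ell=\lceil d\log_2\beta\rceil$.

Let $\Lambda=\mathbb Z^{d+1}/(\beta\mathbb Z\times L\mathbb Z^d)$. Functions on $\Lambda$ are taken antiperiodic in $x_0$ and periodic in the other variables. Their momenta form a set $\Lambda^*\subset\mathbb T^{d+1}$. We identify a function $f$ on $\Lambda^*$ with the corresponding Fourier multiplier. For $q\in\Lambda^*-\Lambda^*$ we write $f^q(k)=f(k+q)$. The letter $B$ denotes a cube in $\mathbb Z^{d+1}$ with $R^{d+1}$ points, where $1\le R\le\beta$.

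**Fields.** Let $\mathcal K$ be a finite-dimensional Hilbert space. Let $\theta_1,\theta_2,\dots$ be the creation operators of an orthonormal basis, acting on the fermionic Fock space $\mathcal F$. They generate a Grassmann algebra $\mathcal A(\mathcal K)$, which we equip with the operator norm. With $\partial_i=\partial/\partial\theta_i$, define for $\omega\in\mathcal A(\mathcal K)$
$$\nabla^r\omega:\mathcal F\to\mathcal K^{\otimes r}\otimes\mathcal F,\qquad \xi\mapsto\big((\partial_{i_1}\cdots\partial_{i_r}\omega)\xi\big)_{i_1,\dots,i_r}.$$

**Lemma 4.** *If $\omega$ is odd and has degree at most $\ell$, then*
$$\|\omega\|\le\sum_{r\ge1}\frac{\ell^{r/2}}{r!}\|\nabla^r\omega\| .$$

*Proof.* In $\omega\omega^*$, move all annihilation operators to the left, using $\theta_i\theta_j^*=\delta_{ij}-\theta_j^*\theta_i$. Since $\omega$ is odd, the term without contractions is $-\omega^*\omega$. Wick's theorem gives
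$$\omega\omega^*+\omega^*\omega=\sum_{r=1}^{\ell}\frac{(-1)^{r-1}}{r!}(\nabla^r\omega)^*\nabla^r\omega .$$
Hence $\|\omega\|\le\sum_{r=1}^\ell(r!)^{-1/2}\|\nabla^r\omega\|$. Now use $r!\le\ell^r$. ∎

For a family $A=(A_x)_{x\in\Lambda}$ of operators between two Hilbert spaces, let
$$\mathfrak m(A)=\sup_B\frac1R\Big\|\sum_{x\in B}A_xA_x^*\Big\|^{1/2}.$$
The square root is the norm of the row operator $(\xi_x)_{x\in B}\mapsto\sum_xA_x\xi_x$. Therefore, with pointwise products,
$$\sup_x\|A_x\|\le\mathfrak m(A)\le\beta^d\sup_x\|A_x\|,\qquad \mathfrak m(AA')\le\mathfrak m(A)\sup_x\|A'_x\|.\tag{3}$$

A *field* is a function $\phi$ on $\Lambda$ with values in the odd part of $\mathcal A(\mathcal K)$. We put
$$[\phi]=\sum_{r\ge1}\frac{\ell^{r/2}}{r!}\,\mathfrak m(\nabla^r\phi),\qquad \|\phi\|=\inf\Big\{\sum_{l=1}^{\ell}2^l[\phi^{(l)}]+\mathfrak m(\phi^{(\infty)})\Big\}.$$
The infimum is over all decompositions $\phi=\sum_l\phi^{(l)}+\phi^{(\infty)}$, where $\phi^{(l)}$ is homogeneous of degree $l$ and $\phi^{(\infty)}$ is an arbitrary field. For fields with several components we use the maximum of the norms.

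Translations, the reflection $x\mapsto-x$, enlarging $\mathcal K$, and multiplication by a periodic function bounded by 1 do not increase the norm. Lemma 4 and (3) give
$$\sup_x\|\phi^{(l)}_x\|\le[\phi^{(l)}]\quad(l\le\ell),\qquad \sup_x\|\phi_x\|\le\|\phi\|.\tag{4}$$

**Lemma 5.** *For any three fields, $\|\phi_1\phi_2\phi_3\|\le7\|\phi_1\|\|\phi_2\|\|\phi_3\|$.*

*Proof.* It suffices to consider one piece of a decomposition of each factor. If one piece is of type $\phi^{(\infty)}$, move it to the left, apply (3) and (4), and count the product as a piece of type $\phi^{(\infty)}$.

Now let $\phi_i$ be homogeneous of degree $l_i\le\ell$. If $l_1+l_2+l_3>\ell$, then
$$\mathfrak m(\phi_1\phi_2\phi_3)\le\beta^d\prod_i[\phi_i]\le\prod_i2^{l_i}[\phi_i],$$
because $2^\ell\ge\beta^d$.

Otherwise, expand $\nabla^r(\phi_1\phi_2\phi_3)$ by the Leibniz rule. There are $r!/(r_1!r_2!r_3!)$ terms with $r_i$ derivatives on $\phi_i$. Up to a sign and a permutation of tensor factors, each is a product of the operators $1\otimes\nabla^{r_i}\phi_i$, and the factors may be taken in any order. Put a factor with $r_i\ge1$ on the left and use (3). Bound the other differentiated factors by (3) and the undifferentiated ones by (4). There are seven choices for the set of differentiated factors, so $[\phi_1\phi_2\phi_3]\le7\prod_i[\phi_i]$. ∎

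For a multiplier $g$ define the norm
$$\Gamma(g)=\sup_BR^{-2}\big\|\mathbf 1_B|g|\mathbf 1_B\big\|_{\ell^2\to\ell^2}.$$

**Lemma 6.** *Let $(M_{ii'})$ be a real positive semidefinite matrix with unit diagonal. There are a space $\mathcal K'$ and fields $X_i^\pm$ over $\mathcal K'$ with*
$$\|X_i^\pm\|\le3\sqrt{\ell\,\Gamma(g)} .$$
*There is also a linear map $\mathbb E$ from fields over $\mathcal K\oplus\mathcal K'$ to fields over $\mathcal K$, of norm at most $\frac43$, which integrates the $X_i^\pm$ as Gaussian Grassmann variables with covariance $\mathbb E\,X^-_{i,x}X^+_{i',y}=M_{ii'}g(x-y)$.*

*Proof.* Take generators $\eta^\pm_{\alpha,x}$, and let $\Omega$ be the vector obtained by applying $\prod2^{-1/2}(1+\eta^-_{\alpha,x}\eta^+_{\alpha,x})$ to the vacuum. Let $\mathbb E$ be the partial expectation in $\Omega$. It is the Gaussian integral with $\mathbb E\,\eta^-_{\alpha,x}\eta^+_{\alpha,x}=\frac12$. Write $M=PP^{\mathsf T}$ with $P$ real, and set
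$$X_i^-=\sqrt2\,g|g|^{-1/2}\sum_\alpha P_{i\alpha}\eta^-_\alpha,\qquad X_i^+=\sqrt2\,(|g|^{1/2})^{\mathsf T}\sum_\alpha P_{i\alpha}\eta^+_\alpha .$$
These fields have the right covariance. They have degree one, and $\mathfrak m(\nabla X_i^\pm)^2=2\Gamma(g)$.

The map $\mathbb E$ is a compression and commutes with derivatives in $\mathcal K$. Hence it does not increase $\mathfrak m$ or $[\,\cdot\,]$. Projection onto a fixed degree does not increase $[\,\cdot\,]$ either, since it is an average of the unitarily implemented maps $\theta\mapsto z\theta$, $|z|=1$, multiplied by phases. Finally, $\mathbb E$ maps degree $l$ into degrees $l,l-2,\dots$, and $\sum_{m\ge0}4^{-m}=\frac43$. ∎

**Multipliers.** Let $\|f\|$ be the norm of a multiplier $f$ as an operator on fields, maximized over $\mathcal K$. It is invariant under transposition and under $f\mapsto f^q$. Testing on plane waves gives $\sup|f|\le\|f\|$. We put
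$$\operatorname{Lip}f=\sup_{q\ne0}\frac{\|f^q-f\|}{|q|},\qquad N_E(f)=\|f\|+E\operatorname{Lip}f .$$
The norm $N_E$ is submultiplicative.

Fix a small $c_0$ and a large $K_0$, depending on $e$. An *$E$-shell* is a translate of a set
$$\{|k_0|\le K_0E,\ |\epsilon(\mathbf k)|\le K_0E\},$$
where $\epsilon$ is real and $\|\epsilon-e\|_{C^1}\le c_0$. An *$E$-symbol* is a function on $\mathbb T^{d+1}$, supported in an $E$-shell, with $|\partial^\alpha f|\le E^{-|\alpha|}$ for $|\alpha|\le d+3$.

**Lemma 7.** *Let $T\le E\le1$. If $g$ is supported in a union of two $E$-shells, then $\Gamma(g)\le CE^2\sup|g|$. If $f$ is an $E$-symbol, then $N_E(f)\le C$.*

*Proof.* We first show that for every $E$-shell $\mathcal S$
$$\|\mathbf 1_B(x)\mathbf 1_{\mathcal S}(k)\|_{\ell^2\to\ell^2}\le C\min(1,RE).\tag{5}$$
We may assume that $E$ is small. Then $\mathcal S$ splits into boundedly many pieces, on each of which some $|\partial_i\epsilon|$ is bounded below. For fixed values of the other spatial momenta, a piece contains at most $CE^2\beta L$ points $(k_0,k_i)$ of the momentum lattice.

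Let $\xi$ have Fourier support in such a piece. By Cauchy–Schwarz in $(k_0,k_i)$ and Plancherel in the other variables, the sum of $|\xi|^2$ over a slice with fixed $(x_0,x_i)$ is at most $CE^2\|\xi\|^2$. The cube $B$ meets $R^2$ slices. This proves (5) and the first claim.

Take a smooth compactly supported partition of unity $\sum_{z\in\mathbb Z^{d+1}}\zeta(\cdot-z)=1$. Let $f_z$ be the symbol whose kernel on $\mathbb Z^{d+1}$ is $\check f(x)\zeta(Ex-z)$. Integration by parts gives
$$|f_z(k)|\le C\langle z\rangle^{-d-2}\int\mathbf 1_{\mathcal S}(k-Ep)\langle p\rangle^{-d-2}dp .$$
By (5), $\|\mathbf 1_Bf_z\|_{\ell^2\to\ell^2}\le C\langle z\rangle^{-d-2}\min(1,RE)$.

The values of $f_zA$ on $B$ depend only on the values of $A$ on a set $B'$ covered by boundedly many cubes of side at most $\min(\beta,R+E^{-1})$. The row operator of $f_zA$ on $B$ is the row operator of $A$ on $B'$, composed with $(\mathbf 1_Bf_z\mathbf 1_{B'})^{\mathsf T}$. Its norm is thus at most
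$$C\langle z\rangle^{-d-2}\min(1,RE)(R+E^{-1})\,\mathfrak m(A)\le C\langle z\rangle^{-d-2}R\,\mathfrak m(A).$$
Summing over $z$ gives $\mathfrak m(fA)\le C\mathfrak m(A)$. Since $f$ commutes with $\nabla^r$ and preserves degrees, $\|f\|\le C$.

Only $d+2$ derivatives were used. Applying the same bound under the integral in $f^q-f=\int_0^1q\cdot\nabla f(\cdot+tq)\,dt$ gives $\operatorname{Lip}f\le C/E$. ∎

We also need to smooth multipliers. Fix an even real $\zeta_0\in C_c^\infty((-\frac12,\frac12)^{d+1})$ with $\zeta_0(0)=1$. For $T\le E\le1$ and $k\in\mathbb T^{d+1}$ put
$$S_E\sigma(k)=\sum_{k'\in\Lambda^*}\mathsf s_E(k-k')\sigma(k'),\qquad \mathsf s_E(p)=|\Lambda|^{-1}\sum_{x\in\mathbb Z^{d+1}}\zeta_0(Ex)e^{-ipx}.$$
The weights sum to 1 for every $k$, and $\mathsf s_E$ is smooth and rapidly decaying on the scale $E$. Consequently
$$N_E(S_E\sigma-\sigma)\le CE\operatorname{Lip}\sigma,\qquad |S_E\sigma(k)-\sigma(k')|\le C(E+|k-k'|)\operatorname{Lip}\sigma .\tag{6}$$
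Moreover, $|\partial^\alpha S_E\sigma|\le C_\alpha E^{-|\alpha|}\|\sigma\|$ for all $\alpha$, and $|\partial^\alpha S_E\sigma|\le C_\alpha E^{1-|\alpha|}\operatorname{Lip}\sigma$ for $\alpha\ne0$.

Choose $J$ and $\gamma\in[2^8,2^{16}]$ with $\gamma^J=\beta$, and let $E_j=\gamma^{-j}$. Let $\chi$ be a smooth decreasing function, equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$.

Given multipliers $\Sigma_0,\dots,\Sigma_j$, put $\sigma_j=\Sigma_0+\dots+\Sigma_j$ and $\sigma_{-1}=0$. Define
$$D_j=D+S_{E_{j+1}}\sigma_j,\qquad\chi_0=\chi(|k_0|/2),\qquad\chi_{j+1}=\chi(|D_j|/E_{j+1}),$$
$$G_j=\frac{\chi_j}{D+\sigma_{j-1}},\qquad g_j=\frac{\chi_j-\chi_{j+1}}{D+\sigma_{j-1}+\chi_j\Sigma_j}.\tag{7}$$
We measure covariances in the norm
$$|g|_j=E_j\|g\|+E_j^{-1}\Gamma(g).$$
A multiplier is called *real* if $\overline{f(k_0,\mathbf k)}=f(-k_0,\mathbf k)$.

**Lemma 8.** *There are $c_1,A>0$ with the following property. Suppose that $j<J$, that the $\Sigma_i$ are real, and that $\sum_{i\le j}E_i^{-1}N_{E_i}(\Sigma_i)\le c_1$. Then $\chi_j\chi_{j+1}=\chi_{j+1}$, and $\chi_J=0$ on $\Lambda^*$ if $j=J-1$. The denominators in (7) do not vanish for $|k_0|\le2$, and*
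$$|g_j|_j\le A,\qquad |g_j^q-g_j|_j\le A|q|/E_j .\tag{8}$$
*For two such sequences,*
$$|g_j-g_j'|_j\le AE_j^{-1}\sum_{i\le j}\|\Sigma_i-\Sigma'_i\| .\tag{9}$$

*Proof.* We have $\|\sigma_j\|+\operatorname{Lip}\sigma_j\le c_1$, and $S_E\sigma_j$ is real-valued at $k_0=0$. Hence $|\operatorname{Im}D_j|\ge|k_0|/2$.

It follows that $\chi_{j+1}$ is a bounded multiple of an $E_{j+1}$-symbol, with $\epsilon=e+S_{E_{j+1}}\sigma_j(0,\cdot)$. It also follows that $\chi_J=0$ on $\Lambda^*$, since $|k_0|\ge\pi T$ there. By (6), $|D_j-D_{j-1}|\le Cc_1E_j$ for $j\ge1$, so $\chi_j=1$ on the support of $\chi_{j+1}$. For $j=0$ this is clear. By reality and the Lipschitz bound, the denominators in (7) also have imaginary part at least $|k_0|/2$ in modulus.

Let $f=\chi_j-\chi_{j+1}$ and $\tau=\sigma_j-S_{E_{j+1}}\sigma_j-(1-\chi_j)\Sigma_j$. Then
$$g_j=\frac f{D_j+\tau}=\sum_{m\ge0}\frac f{D_j^{m+1}}(-\tau)^m .$$
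On the support of $f$ we have $|D_j|\ge E_{j+1}/2$. Thus $f/D_j^{m+1}$ is $(C/E_j)^{m+1}$ times an $E_j$-symbol. By (6) and Lemma 7, $N_{E_j}(\tau)\le Cc_1E_j$. For small $c_1$ the series converges and $N_{E_j}(g_j)\le C/E_j$. The first part of Lemma 7 now gives (8).

For (9), interpolate linearly between the two sequences and differentiate the series. Let $\delta'$ denote the sum on the right of (9). The derivative of each symbol is again a symbol, with an extra factor $C\delta'/E_j$. The derivative of $\tau$ has norm at most $C\delta'$. Lemma 7 then gives (9). ∎

**Effective interactions.** Let $U$ be an even polynomial in Grassmann variables $\psi^\pm_{x,s}$, $x\in\Lambda$. Substituting fields for the variables in its gradient $U'$ gives a polynomial map from fields to fields. Put
$$\varrho_j=12(2A\ell E_j)^{1/2},\qquad \|U\|_j=\frac1{\varrho_jE_j}\sup_{\mathcal K}\ \sup_{\|\phi\|\le\varrho_j}\|U'(\phi)\| .$$
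This is a norm modulo constants. For a homogeneous quartic polynomial it does not depend on $j$.

Let $\mu_g$ be the Gaussian integral with covariance $g$, and let $\mathcal R_gU=-\log\mu_g*e^{-U}$. We use the tree formula [BK, AR]. As a power series in $U$,
$$\mathcal R_gU(\phi)=\sum_{p\ge1}\frac{(-1)^{p-1}}{p!}\sum_{\mathcal T}\int dP_{\mathcal T}(M)\ \mathbb E\Big[\prod_{\{i,i'\}\in\mathcal T}\Delta_{ii'}\prod_{i=1}^pU(\psi_i)\Big]_{\psi_i=\phi+X_i}.\tag{10}$$
Here $\mathcal T$ runs over the trees on $\{1,\dots,p\}$, and $P_{\mathcal T}$ is a probability measure on matrices $M$ as in Lemma 6. The operator $\Delta_{ii'}$ contracts one variable of $\psi_i$ with one of $\psi_{i'}$, using $g$.

Call $U$ *invariant* if it is invariant under translations and $U(2)$ rotations. An invariant quadratic polynomial has the form $\psi^+\Sigma\psi^-$, and we identify it with the multiplier $\Sigma$. We study the recursion
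$$\mathcal R_{g_j}U_j=\text{const}+\Sigma_{j+1}+U_{j+1},\tag{11}$$
where each $U_j$ contains only terms of degree at least 4.

**Lemma 9.** *(a) If $|g|_j\le2A$, $U(0)=0$ and $\|U\|_j\le c$, then $\mathcal R_gU$ exists and is holomorphic in $(g,U)$. It satisfies*
$$\|\mathcal R_gU\|_{j+1}\le C\|U\|_j,\qquad|\mathcal R_gU(0)|\le C\ell|\Lambda|\,\|U\|_j .$$

*(b) Let $U_0$ be invariant with $\|U_0\|_0\le\delta\le c/J$. Let $g_0,\dots,g_j$, $j<J$, be any multipliers with $|g_i|_i\le A$. Then (11) is well defined, and*
$$\|U_{j+1}\|_{j+1}\le C\delta,\qquad\|\Sigma_{j+1}\|\le C\delta E_j .$$
*For two sets of such data,*
$$\|\Sigma_{j+1}-\tilde\Sigma_{j+1}\|\le CE_j\Big(\|U_0-\tilde U_0\|_0+\delta\max_{i\le j}|g_i-\tilde g_i|_i\Big).\tag{12}$$

*Proof.* Let $\|\phi\|\le\varrho_j/2$. By Lemma 6, $\|\phi+X_i\|\le\frac34\varrho_j$. Differentiating (10) in $\phi$ selects a root of the tree. Up to a sign, each term is $\mathbb E\,Y_{\rm root}$, where
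$$Y_i=U^{(k_i+1)}(\phi+X_i)\big[gY_{i_1},\dots,gY_{i_{k_i}}\big].$$
Here $i_1,\dots,i_{k_i}$ are the children of $i$, $U^{(k+1)}$ is the $k$th derivative of the map $U'$, and $g$ acts on the two charge components by $g$ and $-g^{\mathsf T}$.

By Cauchy's estimate,
$$\|U^{(k+1)}(\phi+X_i)\|\le k!\,(4e/\varrho_j)^k\varrho_jE_j\|U\|_j .$$
Since $\|g\|\le2A/E_j$ and $\sum k_i=p-1$, we get
$$\|Y_{\rm root}\|\le\varrho_jE_j\,C^{p-1}\|U\|_j^p\prod_ik_i!\,.$$
The sum of $\prod_ik_i!$ over rooted labelled trees counts labelled plane trees, so it is at most $4^pp!$. Therefore, on the ball of radius $\varrho_j/2$,
$$\|(\mu_g*U)'\|\le\tfrac43\|U\|_j\varrho_jE_j,\qquad\|(\mathcal R_gU-\mu_g*U)'\|\le C\|U\|_j^2\varrho_jE_j .\tag{13}$$

For the constant term, root each tree at the vertex 1. By (4), $\|U(\phi)\|\le C|\Lambda|\varrho_j^2E_j\|U\|_j$ for $\|\phi\|\le\varrho_j$, and the same counting applies. The series thus converges, and the identity $e^{-\mathcal R_gU}=\mu_g*e^{-U}$ extends from small $U$ by analyticity. This proves (a).

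For (b), let $y_j$ be the norm $\|\cdot\|_j$ of the quartic part of $U_j$, and $z_j$ that of the rest. Convolution with $\mu_{g_j}$ changes a quartic polynomial only by terms of lower degree. Each homogeneous part of a holomorphic map on a ball is bounded by the supremum of the map. Passing from radius $\varrho_j/2$ to $\varrho_{j+1}$, we obtain from (13)
$$y_{j+1}\le y_j+11z_j+C(y_j+z_j)^2,\qquad z_{j+1}\le\tfrac12z_j+C(y_j+z_j)^2 .$$
In the second inequality we used $\frac43\gamma^{3/2}\sum_{m\ge5}(2\gamma^{-1/2})^m\le\frac12$.

So $t_j=y_j+22z_j$ satisfies $t_{j+1}\le t_j+Ct_j^2$. As $J\delta$ is small, $t_j\le2t_0\le C\delta$ for all $j\le J$. The linear part of (13) gives $\|\Sigma_{j+1}\|\le C\delta E_j$.

The same bounds hold with $2\delta$ and $2A$ in place of $\delta$ and $A$, and $\Sigma_{j+1}$ is holomorphic in the data. Cauchy's estimate gives (12). ∎

It remains to connect this scheme with the Hamiltonian. Let $\mathsf g(\tau,\mathbf x)$ be the free propagator in continuous time. It has Fourier coefficients $1/D$, and its value at $\tau=0$ is fixed by normal ordering. Put $g_{\rm uv}=\mathsf g-G_0$, where $G_0=\chi_0/D$.

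Take an even Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-2,2]$ and $\operatorname{supp}\hat\varphi\subset(-\pi,\pi)$. We extend variables on $\Lambda$ to continuous time by $(\varphi\psi)(\tau)=\sum_{m\in\mathbb Z}\varphi(\tau-m)\psi(m)$. This preserves the covariance $G_0$. Define
$$V_0(\psi)=(\mathcal R_{g_{\rm uv}}V)(\varphi\psi)$$
by the series (10). Here $V$ denotes the time integral of the interaction, with $a^*,a$ replaced by $\psi^+,\psi^-$. For a polynomial $U$, let $U^q(\psi)=U(e^{-iqx}\psi^+,e^{iqx}\psi^-)$. Then $(\mathcal R_gU)^q=\mathcal R_{g^q}U^q$.

**Lemma 10.** *On the ball $\|V\|_*\le c/\log\beta$ of arbitrary complex perturbations, $V_0$ is holomorphic, and*
$$\|V_0\|_0\le C\|V\|_*\log\beta,\qquad|V_0(0)|\le C|\Lambda|\,\|V\|_* .$$
*If $V$ is an interaction with $\|V\|\le c/\log\beta$, then also $\|V_0^q-V_0\|_0\le C|q|\,\|V\|\log\beta$.*

*Proof.* Pedra and Salmhofer [PS, Theorem 2.4] proved that
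$$\big|\det\big(\langle u_i,v_{i'}\rangle\,\mathsf g(x_i-y_{i'})\big)_{i,i'\le m}\big|\le4^m$$
for all points $x_i,y_{i'}$ and all unit vectors $u_i,v_{i'}$. By Gram's inequality and the Laplace expansion, $g_{\rm uv}$ obeys the same bound with a larger constant.

The Fourier transform of $g_{\rm uv}$ is $(1-\chi_0)/(ik_0)$ plus a smooth function which is integrable together with all its derivatives. Hence $(1+|x|)g_{\rm uv}(x)$ is bounded in $L^1$, uniformly in $\beta$ and $L$.

In (10), integrate the $p-1$ tree lines in $L^1$, and use the determinant bound for the expectation. At most $2p+2$ variables remain after the tree lines are removed. Give each external variable a weight $H_1\ge1$. The terms of order $p$ then have total norm at most $(C\|V\|_*)^pH_1^{2p+2}$, where kernels are measured as in $\|\cdot\|_*$.

By Lemma 5, the gradient of a term of degree $m$ with kernel of norm 1 is at most $(C\varrho_0)^{m-1}$ on the ball of radius $\varrho_0$. Take $H_1=C\varrho_0$, so that $H_1^2\le C\log\beta$. This gives the first bound. The choice $H_1=1$ gives the second.

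For the last claim we may assume $|q|\le1$. The polynomial $V_0^q$ is obtained by the same construction from $V^q$, $g_{\rm uv}^q$ and $e^{-iq_0\tau}\varphi(\tau)$. Each of these differs from its value at $q=0$ by $O(|q|)$:

- We have $\|V^q-V\|_*\le C|q|\|V\|$, by the definition of $\|V\|$.
- The kernel $g^q_{\rm uv}-g_{\rm uv}$ has $L^1$ norm $O(|q|)$. It is continuous and its Fourier coefficients are $O(|q|/(1+k_0^2))$, so Gram's inequality bounds its determinants by $(C|q|)^m$.
- The change of $\varphi$ is bounded by $|q||\tau\varphi(\tau)|$.

The estimates above therefore hold for the linear interpolation of these data, with a complex parameter of modulus up to $c/|q|$. The Schwarz lemma gives the claim. ∎

The Dyson series and Wick's theorem give
$$\frac{\operatorname{Tr}e^{-\beta H}}{Z_{\rm free}}=\mu_{G_0}*e^{-V_0}(0),\qquad \mathcal G=G_0-G_0^2Q_0\quad(|k_0|\le1),\tag{14}$$
where $Z_{\rm free}$ is the partition function for $V=0$ and $Q_0$ is the quadratic part of $\mathcal R_{G_0}V_0$. Indeed, after the second identity is multiplied by the partition function, both sides of each identity are holomorphic in $V$ and have the same Taylor series.

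*Proof of Theorem 1.* Write $V_0=\text{const}+\Sigma_0+U_0$, and define $g_j,\Sigma_{j+1},U_{j+1}$ inductively by (7) and (11). Every step commutes with the antilinear, order reversing involution $\psi^\pm(\tau,\mathbf x)\mapsto\psi^\mp(-\tau,\mathbf x)$. As $V$ is self-adjoint, all $\Sigma_j$ are real.

We claim that
$$N_{E_j}(\Sigma_j)\le C\lambda\log\beta\;E_j\qquad(0\le j\le J).\tag{15}$$
For $j=0$ this is Lemma 10. Suppose it holds up to $j$. Since $J\le\log\beta$, Lemma 8 applies when $\varepsilon$ is small. Lemma 9 with $\delta=C\lambda\log\beta$ then bounds $\|\Sigma_{j+1}\|$.

The data $(U_0^q,g_0^q,\dots,g_j^q)$ produce $\Sigma_{j+1}^q$. So (12), (8) and Lemma 10 give
$$\|\Sigma_{j+1}^q-\Sigma_{j+1}\|\le CE_j\big(\delta|q|+\delta|q|/E_j\big)\le C\delta|q| .$$
The constant $A$ does not depend on the constant in (15), so the induction closes. In particular $\|\sigma_j\|+\operatorname{Lip}\sigma_j\le C\varepsilon$.

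Let $Z_j=(1+G_j\Sigma_j)^{-1}$. By (7) and the nesting of the cutoffs, $Z_jG_j=g_j+G_{j+1}$. Completing the square gives
$$\mathcal R_{G_j}(\Sigma_j+U_j)(\phi)=2\sum_k\log Z_j(k)+\phi^+Z_j\Sigma_j\phi^-+(\mathcal R_{G_{j+1}}\mathcal R_{g_j}U_j)(Z_j\phi).\tag{16}$$
Since $G_J=0$, iterating (16) evaluates (14).

Let $Q_j$ be the quadratic part of the left side of (16). Then $Q_J=\Sigma_J$, and
$$Q_j=Z_j\Sigma_j+Z_j^2Q_{j+1},\qquad G_j-G_j^2Q_j=Z_jG_j-(Z_jG_j)^2Q_{j+1}.$$
Fix $k$ with $|k_0|\le1$, and let $j$ be the last index with $\chi_j(k)=1$. At this $k$ we have $Z_iG_i=G_{i+1}$ for $i<j$. Hence
$$\mathcal G=\frac1{D+\sigma_j}-\frac{Q_{j+1}}{(D+\sigma_j)^2}.$$

As $\chi_{j+1}(k)<1$, we have $|D+\sigma_j|\ge c(E_j+|k_0|)$. Thus $|Z_{j+1}|\le2$. Also $Z_i=1$ for $i\ge j+2$, so (15) gives $|Q_{j+1}|\le C\varepsilon E_j$.

Define $\tilde e=e+S_T\sigma_J(0,\cdot)$. It is real, and $\|\tilde e-e\|_{C^1}\le C\varepsilon$. By (6) and (15),
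$$|D+\sigma_j-ik_0-\tilde e|\le C\varepsilon(E_j+|k_0|).$$
This proves (a).

For (b), repeat the steps (16) for $H+W$, keeping the *unperturbed* $\Sigma_j$ and $g_j$. Whatever is left of the quadratic part is included in the remainder $U_j^W$. By Lemma 10, Lemma 9(a) and Cauchy's estimate,
$$\|U_j^W-U_j\|_j\le C^{j+1}\|W\|_*\log\beta$$
as long as the right side is small. Since $C^J$ is at most a fixed power of $\beta$, this holds for all $j$ when $\|W\|_*<\beta^{-C'}$.

The logarithm of the ratio of the partition functions is the sum of the changes of the constant terms. By the same lemmas it is holomorphic, and bounded by $|\Lambda|$ if $C'$ is large. ∎

We record a stability estimate. Let $V,V'$ satisfy the assumptions of Theorem 1, and put $d_j=\sum_{i\le j}\|\Sigma_i-\Sigma_i'\|$. Lemma 10, (9) and (12) give $d_0\le C\|V-V'\|\log\beta$ and
$$d_{j+1}\le(1+C\lambda\log\beta)\,d_j+CE_j\|V-V'\|\log\beta .$$
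Therefore
$$\sup|\tilde e-\tilde e'|\le C\|V-V'\|\log\beta .\tag{17}$$

*Proof of Corollary 2.* By the spectral theorem there is a probability measure $\mathsf A$, depending on $\mathbf k$, such that
$$\mathcal G(k)=\int\frac{d\mathsf A(\xi)}{ik_0+\xi},\qquad n(\mathbf k)=\int F\,d\mathsf A,\qquad F(\xi)=\frac1{1+e^{\beta\xi}} .$$
Put $x=\tilde e(\mathbf k)$, and choose an allowed frequency $k_0\in(0,1]$ comparable to $|x|+T$. Theorem 1 says that $Y(\xi)=(x-\xi)/(\xi+ik_0)$ has mean $O(\varepsilon)$. So the same is true of
$$\operatorname{Im}Y=\frac{k_0(\xi-x)}{\xi^2+k_0^2}\qquad\text{and}\qquad-\operatorname{Re}Y-\frac x{k_0}\operatorname{Im}Y=\frac{(\xi-x)^2}{\xi^2+k_0^2}.$$
For $|\xi-x|\le ck_0$ we have $|F'|\le C/k_0$ and $|F''|\le C/k_0^2$. Hence, for some $\kappa$ with $|\kappa|\le C$ and all $\xi$,
$$|F(\xi)-F(x)-\kappa\operatorname{Im}Y(\xi)|\le C\frac{(\xi-x)^2}{\xi^2+k_0^2}.$$
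Integrating proves (a).

For (b), let $O=\sum_{\mathbf p,s}b((\mathbf p-\mathbf k)/\eta)a^*_{\mathbf ps}a_{\mathbf ps}$ and $|t|\le\eta^3$. Then $\|tO\|\le C\eta^2$. After adjusting $c$ and $\beta_0$, part (a) applies to $H+tO$, with $\varepsilon+\eta$ in place of $\varepsilon$.

By (17), the perturbation changes $\tilde e$ by at most $\eta$. If $|\tilde e(\mathbf k)|\ge C\eta$, the value of $\bar n(\mathbf k)$ in each of these Gibbs states is thus within $C(\varepsilon+\eta)$ of $\mathbf 1(\tilde e(\mathbf k)<0)$.

The ground state energy and the free energy differ by at most $L^dT\log4$. For a ground state $\Psi$ of $H$, the variational principle therefore gives
$$t\langle\Psi,O\Psi\rangle\ge\int_0^t\langle O\rangle_{H+t'O}\,dt'-L^dT\log4 .$$
Take $t=\pm\eta^3$ and divide by the total weight, which is comparable to $(\eta L)^d$. The last term contributes $O(T\eta^{-d-3})=O(\eta)$. ∎

*Proof of Theorem 3.* We first construct a holomorphic free energy with a fixed Fermi sphere. Let $V$ range over a finite-dimensional complex space of quartic interactions, spanned by self-adjoint ones. We assume that their kernels in momentum space are rotation invariant and vanish unless all momenta lie in $\{|\mathbf k|\le\frac32\}$.

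Put $\kappa=\log^{-3}\beta$, and let $\mathcal N$ be the number operator. We consider $V+\nu\mathcal N$ with $\|V\|<\kappa^2$ and $\nu\in\mathbb C$, $|\nu|<\kappa$. Now $\varepsilon=2\kappa\log^2\beta$, which is small for large $\beta$.

For $V=0$ we have $U_0=0$, and $\Sigma_0=\nu$ for $|k_0|\le1$. By Lemma 10 and the Schwarz lemma, $\|U_0\|_0$ and $\sup_{|k_0|\le1}|\Sigma_0-\nu|$ are at most $\delta=C\kappa^2\log\beta$.

We run (7) and (11) with the fixed cutoffs $\chi_j=\chi(|D|/E_j)$, $j\ge1$. These are nested symbols, and $\chi_J=0$ on $\Lambda^*$. In the proof of (8), reality is then needed only to bound $|D_j|$ from below on the support of $\chi_j-\chi_{j+1}$. So (8), and with it the induction step for (15), remain valid provided that
$$|\sigma_j(k)|\le C\varepsilon(E_j+|D(k)|)\qquad(|k_0|\le2).\tag{18}$$
The resulting $\Sigma_{j+1}$ is holomorphic in $(V,\nu)$, and $\|\Sigma_{j+1}\|\le C\delta E_j$.

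As $L\to\infty$, each $\Sigma_j$ constructed in this way converges to a limit which is rotation invariant for $|\mathbf k|<2$. This follows by induction. The expansion in powers of the vertices converges uniformly in $L$. Each term is a finite sum of Feynman graphs, whose momentum sums are Riemann sums of uniformly convergent continuous functions. The limiting integrals are rotation invariant, since $4\cdot\frac32<2\pi$ makes momentum conservation exact. By (15) and Vitali's theorem, the convergence is uniform in $k$ and locally uniform in the parameters.

Let $\Phi_j(V,\nu)$ be the limit of $\sigma_j$ on the unit sphere, averaged over $k_0=\pm\pi T$. We claim that there are holomorphic functions $\nu_j(V)$ with $\Phi_j(V,\nu_j)=0$, such that $\Phi_j$ is defined and
$$|\partial_\nu\Phi_j-1|\le C(j+1)\delta/\kappa\le\tfrac12\quad\text{on }\ \Omega_j=\{|\nu-\nu_j(V)|<\kappa E_j/4\}.$$
For $j=0$ this follows from $|\Phi_0-\nu|\le\delta$, by Rouché's theorem and Cauchy's estimate.

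Assume the claim for $j$. Then $|\Phi_j|\le\kappa E_j$ on $\Omega_j$. Together with rotation invariance and the Lipschitz bound, this gives (18) on compact subsets of $\Omega_j$ for large $L$. Hence $\Phi_{j+1}$ is defined on $\Omega_j$, and $|\Phi_{j+1}-\Phi_j|\le C\delta E_j$.

By Rouché's theorem, $\Phi_{j+1}$ has a unique zero $\nu_{j+1}$, and $|\nu_{j+1}-\nu_j|\le C\delta E_j$. So $\Omega_{j+1}$ lies in the inner half of $\Omega_j$, where Cauchy's estimate gives the bound on the derivative. This proves the claim. By uniqueness, $\nu_J(V)$ is real for self-adjoint $V$.

Set $\nu=\nu_J(V)$. For self-adjoint $V$, (14) and (16) give
$$\log\frac{\operatorname{Tr}e^{-\beta H}}{Z_{\rm free}}=-V_0(0)-\sum_{j<J}\mathcal R_{g_j}U_j(0)+2\sum_k\log\prod_{j<J}(1+G_j\Sigma_j)(k).$$
If $j\ge-1$ is the last index with $\chi_j(k)=1$, where $j=-1$ means that there is none, the product telescopes to $(1+\sigma_j/D)(1+G_{j+1}\Sigma_{j+1})$. By (18) this is within $C\varepsilon$ of 1, also for complex $V$. The right side therefore extends holomorphically in $V$ and is bounded by $C|\Lambda|$.

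By Montel's theorem we obtain a holomorphic function $\mathsf F_\beta$ on $\{\|V\|<\kappa^2\}$, with $|\mathsf F_\beta|\le C$. For self-adjoint $V$ it is the infinite-volume free energy density with interaction $V+\nu_J(V)\mathcal N$.

Finally we remove the shift of the chemical potential by a dilation. Measuring momenta in units of $1+t$ turns $H_\lambda$ into
$$(1+t)^2\big(H_0+(1-(1+t)^{-2})\mathcal N+\lambda V(t)\big).$$
Here $V(t)$ is built from $u((1+t)\mathbf k)$ and $(1+t)^{-2}v(\mathbf y/(1+t))$. It is smooth in $t$ near 0, with derivatives controlled by the norms in the theorem. Let $V^N(t)$ be its Taylor polynomial of degree $N$.

For complex $|\lambda|<c\kappa^2$, Rouché's theorem gives a unique small holomorphic solution $t(\lambda)$ of
$$1-(1+t)^{-2}=\nu_J(\lambda V^N(t)).$$
It is real for real $\lambda$ and vanishes at $\lambda=0$. By the Schwarz lemma, $|t(\lambda)|\le C|\lambda|\kappa^{-2}$.

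The ground state energy density is Lipschitz in the interaction, and differs from the free energy density by $O(T)$. So for real $\lambda$,
$$\mathcal E(\lambda)=(1+t(\lambda))^{d+2}\,\mathsf F_\beta\big(\lambda V^N(t(\lambda))\big)+O\big(T+|\lambda|\,|t(\lambda)|^{N+1}\big).$$
The first term on the right is holomorphic and bounded for $|\lambda|<c\log^{-6}\beta$.

Given a small $r>0$, take $\beta=\lceil r^{-N-1}\rceil$, and let $P_r$ be the Taylor polynomial of degree $N$ of this term. Then
$$\sup_{|\lambda|\le r}|\mathcal E(\lambda)-P_r(\lambda)|\le Cr^{N+1/2}.$$
The $m$th coefficient of $P_r-P_{r/2}$ is thus $O(r^{N+1/2-m})$. Consequently $P_{2^{-i}r}$ converges as $i\to\infty$ to a polynomial $P$ with $|\mathcal E(\lambda)-P(\lambda)|\le C|\lambda|^{N+1/2}$.

Such a polynomial is unique, so its coefficients do not depend on $N$. Applying the result with $N+1$ in place of $N$ completes the proof. ∎
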